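\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,hyperref}
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\T{{\mathbb T}}
\def\CC{{\mathcal C}}
\def\E{{\mathcal E}}
\def\W{{\mathcal W}}
\def\pr{{\mathrm p}}
\def\Ad{{\mathrm{Ad}}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\esp}[1]{\underset{#1}{\mathbb E}}
\newcommand{\qed}{\hfill $\Box$}

\begin{document}

\title{Strong Banach Property (T) for All Higher Rank Groups and Their Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lafforgue and Liao proved strong Banach property (T) for simple algebraic groups of higher rank over non archimedean local fields, and Yao recently proved it for $SL_3(\R)$. We prove it for all higher rank groups over all local fields, including $Sp_4(\R)$ and its universal cover, and for all their lattices. The new ingredient is a H\"older estimate for representations of compact Lie groups on Banach spaces of type $>1$, which holds under a bracket generating condition alone. We then determine which connected Lie groups, lattices in connected Lie groups, and connected $p$-adic linear algebraic groups have strong Banach property (T).
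\end{abstract}

\tableofcontents

\section{Introduction}

Strong Banach property (T) was introduced by V.~Lafforgue, who established it for $SL_3$ over a non archimedean local field $F$ \cite{laf-duke,laf-jta}. Liao \cite{liao} obtained it for every connected almost $F$-simple group of $F$-split rank $\geq2$. Lafforgue asked in \cite{laf-jta} whether the same is true over archimedean fields. In this paper we show that it is, for all higher rank groups and all their lattices.

We first fix the terminology, which comes from \cite{laf-jta}.

\begin{defi}
A class $\E$ of complex Banach spaces is of type $>1$ if there are $p>1$ and $T<\infty$ such that every finite family $(x_i)$ in every $E\in\E$ satisfies
$$\Big(\esp{\varepsilon_i=\pm1}\Big\|\sum_i\varepsilon_ix_i\Big\|^2\Big)^{1/2}\leq T\Big(\sum_i\|x_i\|^p\Big)^{1/p}.$$
\end{defi}

Let $\ell$ be a continuous length function on a locally compact group $G$. We write $\E_{G,\ell}$ for the class of strongly continuous representations $(E,\pi)$ with $E\in\E$ and $\|\pi(g)\|\leq e^{\ell(g)}$ for all $g$. The algebra $\CC^\E_\ell(G)$ is the completion of $C_c(G)$ for $\|f\|=\sup_{(E,\pi)\in\E_{G,\ell}}\|\pi(f)\|$.

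\begin{defi}\label{def-T}
The group $G$ has strong Banach property (T) if, for every class $\E$ of type $>1$ stable under duality and complex conjugation and for every $\ell$, there is $s_0>0$ with the following property. For all $C>0$ and $s\in[0,s_0]$, the algebra $\CC^\E_{C+s\ell}(G)$ contains a real self-adjoint idempotent $\pr$ such that $\pi(\pr)E=E^{\pi(G)}$ for all $(E,\pi)\in\E_{G,C+s\ell}$. If this is required only for the class of Hilbert spaces, $G$ is said to have strong property (T).
\end{defi}

As in \cite{dls}, a \emph{higher rank group} is a finite product of groups of the following two kinds: connected simple Lie groups of real rank $\geq2$, possibly with infinite center, and groups of $F$-points of connected almost $F$-simple algebraic groups of $F$-split rank $\geq 2$ over arbitrary local fields $F$.

\begin{thm}\label{main}
Every higher rank group, and every lattice in a higher rank group, has strong Banach property (T).
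\end{thm}

For real groups, the conclusion was known for restricted classes of Banach spaces \cite{laf-duke,dls-sl3,dlds}. De la Salle \cite{dls} extended these results and the non archimedean ones to non cocompact lattices. These papers reduce theorem \ref{main} to H\"older estimates for two families of averaging operators, $T_\delta$ on the $2$-sphere and $S_\theta$ on $SU(2)$, acting on vector valued functions.

The closest earlier work is that of Yao \cite{yao}, who proved the estimate for $T_\delta$ and deduced theorem \ref{main} for $SL_3(\R)$ and its lattices. By \cite{dls}, that estimate also settles the simple Lie groups whose Lie algebra contains $\fr{sl}_3(\R)$. It does not reach $Sp_4(\R)$ and its covers, $Sp_4(\C)$, $SO(2,n)$, $SU(2,n)$ or $Sp(2,n)$, for which $S_\theta$ is needed. Yao's method applies to curves in a surface with non vanishing rotational curvature, whereas $S_\theta$ averages over curves in a manifold of dimension $3$. Our theorem \ref{holder} requires only that two Lie subalgebras generate the ambient one, and it covers both families.

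We also remove the assumption of semisimplicity.

\begin{thm}\label{classif}
(a) Let $G$ be a connected Lie group, and let $\Gamma$ be either $G$ or a lattice in $G$. The following are equivalent:
\begin{itemize}
\item[(i)] $\Gamma$ has strong Banach property (T);
\item[(ii)] $\Gamma$ has strong property (T);
\item[(iii)] $G$ has Kazhdan's property (T), and no quotient of $G$ is a simple Lie group of real rank one.
\end{itemize}
(b) Let $G$ be the group of $F$-points of a connected linear algebraic group over a finite extension $F$ of $\Q_p$. Then $G$ has strong Banach property (T) if and only if it has Kazhdan's property (T).
\end{thm}

For instance, $SL_3(\Z)\ltimes\Z^3$ and $Sp_4(\Z)\ltimes\Z^4$ have strong Banach property (T). Lie groups with Kazhdan's property (T) are described in \cite{wang,cornulier}, and strong property (T) for some non semisimple Lie groups is noted in \cite{dls}.

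{\bf Remark.} Type $>1$ cannot be relaxed in these theorems: for a non compact group, the representation on $L^1(G)$ is an obstruction \cite{laf-jta,liao}. We do not treat non semisimple groups in positive characteristic, and we do not try to optimize $s_0$.

Proposition 5.6 of \cite{laf-jta} and theorem 1.5 of \cite{liao} now give the following applications.

\begin{cor}
Let $\Gamma$ be one of the groups which have strong Banach property (T) by theorem \ref{main} or \ref{classif}, and let $E$ be a Banach space of type $>1$. Every continuous affine isometric action of $\Gamma$ on $E$ has a fixed point. If $\Gamma$ is discrete and $(\Gamma_i)$ are subgroups of finite index tending to infinity, then the expanders $\Gamma/\Gamma_i$ do not embed uniformly in $E$.
\end{cor}

This applies to the Cayley graphs of $Sp_4(\Z/n\Z)$ defined by a finite generating set of $Sp_4(\Z)$. For superreflexive $E$, and for higher rank groups with finite center and their lattices, the corollary was proved by de Laat and de la Salle \cite{dlds-uc}, following work of Oppenheim \cite{opp}. That result settled a conjecture of \cite{bfgm}.

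In section 2 we state the estimate for compact Lie groups and derive theorem \ref{main} from it. In section 3 we prove this estimate by induction on the length of a Lie bracket, using an inequality for one-parameter groups which is proved in section 4. Section 5 contains the proof of theorem \ref{classif}.

\section{Strong Banach property (T) for higher rank groups}

From now on $\E$ is a class of type $>1$. We enlarge it so that it is stable under closed subspaces and quotients. This preserves the type, as well as the stability conditions of definition \ref{def-T} when they are assumed. Under these conditions the usual involution of $C_c(G)$ is isometric for the norm of $\CC^\E_\ell(G)$. The letter $c$ denotes constants which may change from line to line.

Let $E\in\E$ and $\T=\R/2\pi\Z$. For $\delta\in[-1,1]$ and $f\in L^2(\mathbb S^2;E)$, let $T_\delta f(x)$ be the mean of $f$ over the circle $\{y:\langle x,y\rangle=\delta\}$. For $\theta\in\R$ and $f\in L^2(SU(2);E)$, let
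$$S_\theta f(u)=\esp{\varphi\in\T}\,f\Big(\frac1{\sqrt2}\begin{pmatrix}e^{-i\theta}&-e^{i\varphi}\\e^{-i\varphi}&e^{i\theta}\end{pmatrix}u\Big).$$

We use theorems 1.4 and 1.5 of \cite{dls}, in the version for products of simple groups given in the same paper. We need them only for ordinary representations.

\begin{thm}[de la Salle]\label{criterion}
Suppose that there are $c,\gamma>0$ such that, for every $E\in\E$ and all $\delta,\theta,\theta'$,
\begin{equation}\label{TS}
\|T_\delta-T_0\|\leq c|\delta|^\gamma,\qquad\|S_\theta-S_{\theta'}\|\leq c|\theta-\theta'|^\gamma.
\end{equation}
Let $\Delta$ be a higher rank group or a lattice in one, with the word length $|\cdot|$ of a compact symmetric generating set. Then there are $s_1,t,c_1>0$ and probability measures $m_n$ supported in $\{|g|\leq n\}$ with the following property. For every strongly continuous representation $\pi$ of $\Delta$ on a space in $\E$ with $\|\pi(g)\|\leq Le^{s_1|g|}$, there is an operator $P$ such that
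$$\|\pi(m_n)-P\|\leq c_1L^2e^{-tn},\qquad\pi(g)P=P\quad(g\in\Delta).$$
\end{thm}

Both inequalities in \eqref{TS} are special cases of the next theorem.

\begin{thm}\label{holder}
Let $K$ be a compact connected Lie group with a bi-invariant Riemannian distance $d$, and let $H_1,H_2$ be closed subgroups. Denote the Lie algebras by $\fr k,\fr h_1,\fr h_2$. Let $g_0\in K$ be such that $\fr h_1$ and $\Ad(g_0)\fr h_2$ generate $\fr k$ as a Lie algebra. Then there are $c,\gamma>0$ and a neighbourhood $\mathcal V$ of $g_0$ such that, for every strongly continuous isometric representation $\pi$ of $K$ on a space in $\E$,
$$\|P_1\big(\pi(g)-\pi(g')\big)P_2\|\leq c\,d(g,g')^\gamma\qquad(g,g'\in\mathcal V),$$
where $P_i$ is the mean of $\pi$ over $H_i$.
\end{thm}

\begin{prop}\label{prop-TS}
The inequalities \eqref{TS} hold for every class $\E$ of type $>1$.
\end{prop}

{\bf Proof assuming theorem \ref{holder}:} The spaces $L^2(\Omega;E)$, with $E\in\E$ and $\Omega$ a probability space, form a class of type $>1$. We apply the theorem to this class. Since $T_\delta$ and $S_\theta$ are contractions and $\T$ is compact, local estimates suffice.

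Take $K=SO(3)$, let $H_1=H_2$ be the stabilizer of a unit vector $e$, and let $\pi$ be the right regular representation on $L^2(K;E)$. The range of $P_1$ is $L^2(\mathbb S^2;E)$, and $P_1\pi(g)P_1$ acts on it as $T_{\langle ge,e\rangle}$. If $g_0e\perp e$, then $\fr h_1$ and $\Ad(g_0)\fr h_1$ are distinct lines, so they generate $\fr{so}(3)$. This gives the first inequality.

For the second, let $\lambda$ be the left regular representation of $SU(2)$ on $B=L^2(SU(2);E)$, and put
$$X=\begin{pmatrix}i&0\\0&-i\end{pmatrix},\qquad d_t=e^{tX},\qquad w=\frac1{\sqrt2}\begin{pmatrix}1&1\\-1&1\end{pmatrix}.$$
The inverse of $d_{-y}wd_{y+\theta}$ is the matrix in the definition of $S_\theta$, with $\varphi=-2y-\theta$. Hence $S_\theta=\mathbb E_{y\in\T}\,\lambda(d_{-y}wd_{y+\theta})$. Take
$$K=SU(2)\times\T,\qquad H_1=H_2=\{(d_t,t):t\in\T\},$$
and let $K$ act on $L^2(\T;B)$ by $\pi(k,t)f(y)=\lambda(k)f(y-t)$. Define contractions $J:B\to L^2(\T;B)$ and $J':L^2(\T;B)\to B$ by
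$$J\xi(y)=\lambda(d_y)\xi,\qquad J'f=\esp{y\in\T}\lambda(d_{-y})f(y).$$
Then $JJ'=P_1$ and $J'J=1$, so
$$S_\theta=J'\pi(w,-\theta)J=J'P_1\pi(w,-\theta)P_1J.$$
It remains to check that $(X,1)$ and $(wXw^{-1},1)$ generate $\fr{su}(2)\oplus\R$. The matrices $X$ and $wXw^{-1}$ are linearly independent, so the generated algebra projects onto $\fr{su}(2)$. Its derived algebra is therefore $\fr{su}(2)\oplus0$. As it also contains $(X,1)$, it is the whole algebra. \qed

{\bf Remark.} The first argument works on $\mathbb S^n$ for all $n\geq2$, because $\fr{so}(n)$ is a maximal subalgebra of $\fr{so}(n+1)$. So type $>1$ implies all the conditions on Banach spaces in theorem 1.5 of \cite{dls}. The converse is noted there, and the equivalence was expected there.

\begin{lem}\label{idem}
Let $\E$ be stable under duality and complex conjugation. Let $\pr\in\CC^\E_\ell(G)$ be a limit of real functions of integral $1$, and suppose that $\pi(\pr)E\subset E^{\pi(G)}$ for all $(E,\pi)\in\E_{G,\ell}$. Then $\pr$ is a real self-adjoint idempotent and $\pi(\pr)E=E^{\pi(G)}$.
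\end{lem}

{\bf Proof:} Both $\pr$ and $\pr^*$ are limits of functions of integral $1$, so they fix every invariant vector. Thus $\pi(\pr)E=E^{\pi(G)}$ and $\pr^2=\pr=\pr^*\pr$. \qed

{\bf Proof of theorem \ref{main} assuming theorem \ref{holder}:} Let $\Delta$ be the group in question, and let $\ell$ be a length function on it. By proposition \ref{prop-TS}, theorem \ref{criterion} applies. Choose $\kappa$ with $\ell(g)\leq\kappa(|g|+1)$, and a real $f\in C_c(\Delta)$ of integral $1$. For $s\leq s_1/\kappa$ the sequence $m_n*f$ is Cauchy in $\CC^\E_{C+s\ell}(\Delta)$. Its limit acts in each representation as $P\pi(f)$, whose range consists of invariant vectors. We conclude by lemma \ref{idem}. \qed

\section{Proof of theorem \ref{holder}}

We regularize $g\mapsto P_1\pi(g)P_2$ at a small scale $h$, and show that the regularized function is almost constant at a larger scale $h^{1-\eta}$. This is clear in the directions of $\fr h_1$ and $\fr h_2$, and we propagate it to their iterated brackets. The scheme is modelled on H\"ormander's \cite{hor}; for scalar functions, the corresponding smoothing theorem for averaging operators is in \cite{cnsw}. Averages along two one-parameter subgroups are also used to control their commutator in \cite{opp,dlds-uc}, by means of uniform convexity. Here the geometry of $E$ enters only through the following proposition.

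\begin{prop}\label{one-param}
There are $\alpha\in(0,1)$ and $c>0$, depending only on $\E$, with the following property. Let $(U_t)_{t\in\R}$ be a strongly continuous group of isometries of $E\in\E$, and define $R$ on $L^2([0,1];E)$ by
$$Rf(x)=\int_0^1U_{xy}f(y)\,dy.$$
Then $\|R(U_\varepsilon-1)\|\leq c|\varepsilon|^\alpha$ for $|\varepsilon|\leq1$, where $U_\varepsilon$ acts pointwise on functions.
\end{prop}

It is proved in section 4. Rescale the metric of $K$ so that $|[X,Y]|\leq|X||Y|$ on $\fr k$, and fix $h_0\in(0,1/2]$ smaller than half the injectivity radius. For $0<h\leq h_0$, let $Q_h$ be the mean of $\pi$ over the ball of center $1$ and radius $h$. It is a contraction, it commutes with $\pi(K)$, and it tends strongly to $1$ as $h\to0$. Two balls of radius $h$ whose centers are at distance $r\leq h$ differ only inside an annulus of radii $h-r$ and $h+r$. Hence
\begin{equation}\label{lip}
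\|(\pi(g)-\pi(g'))Q_h\|\leq c\,d(g,g')/h\qquad(g,g'\in K).
\end{equation}

Put $\Phi_h(g)=P_1\pi(g)Q_hP_2$. This function is left $H_1$-invariant and right $H_2$-invariant. Let $\W_1$ be the set of elements of $\fr h_1\cup\fr h_2$ of norm $\leq1$, and let
$$\W_{k+1}=\{[X,W]:X\in\W_1,\ W\in\W_k\},\qquad\eta_k=\tfrac14(\alpha/6)^{k-1}.$$
All elements of $\W_k$ have norm $\leq1$.

\begin{lem}\label{brackets}
Let $k\geq1$ and $b\geq1$. For all $W\in\W_k$, $0<h\leq h_0$, $|t|\leq h^{1-\eta_k}$ and $Y\in\fr k$ with $|Y|\leq bh^{3/4}$, we have
$$\|\Phi_h(e^{Y+tW})-\Phi_h(e^Y)\|\leq c\,h^{\eta_k}.$$
The constant $c$ depends only on $\E,K,k,b$. In particular it does not depend on $H_1,H_2$ or $\pi$.
\end{lem}

{\bf Proof of theorem \ref{holder} assuming lemma \ref{brackets}:} Consider the sets $\W_k$ associated with the pair $(H_1,g_0H_2g_0^{-1})$. Their union spans the Lie algebra generated by $\fr h_1$ and $\Ad(g_0)\fr h_2$, so it contains a basis $W_1,\dots,W_m$ of $\fr k$, say with $W_i\in\W_{k_i}$. In the bracket defining $W_i$, replace each entry $\Ad(g_0)X$ taken from $\Ad(g_0)\fr h_2$ by $\Ad(g)X$. We obtain an element $W_i(g)$ of the set $\W_{k_i}$ associated with $(H_1,gH_2g^{-1})$, which depends continuously on $g$. For $g$ in a compact neighbourhood $\mathcal V$ of $g_0$, every $Y\in\fr k$ can therefore be written $Y=\sum_it_iW_i(g)$ with $|t_i|\leq c|Y|$.

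Let $\eta=\frac12\min_i\eta_{k_i}$, let $g\in\mathcal V$, and put $P_2^g=\pi(g)P_2\pi(g)^{-1}$. We take $h$ smaller than a constant independent of $g$ and $\pi$. If $|Y|\leq h^{1-\eta}$, then $|t_i|\leq h^{1-2\eta}\leq h^{1-\eta_{k_i}}$. We add the vectors $t_iW_i(g)$ one at a time, applying lemma \ref{brackets} to $(H_1,gH_2g^{-1})$ with $b=m$. This gives
$$\|P_1(\pi(e^Y)-1)Q_hP_2^g\|\leq c\,h^\eta.$$
Averaging over the ball of radius $h'=h^{1-\eta}$, we get $\|P_1(Q_{h'}Q_h-Q_h)P_2^g\|\leq ch^\eta$. On the other hand, \eqref{lip} gives $\|Q_{h'}Q_h-Q_{h'}\|\leq ch/h'=ch^\eta$. Therefore
$$\|P_1(Q_h-Q_{h^{1-\eta}})P_2^g\|\leq c\,h^\eta.$$
Apply this at the scales $h_j=h^{(1-\eta)^{-j}}$, $j\geq1$, and sum. Since $h_j\leq2^{-j\eta}h$ and $Q_{h_j}\to1$ strongly, we obtain
$$\|P_1(1-Q_h)\pi(g)P_2\|=\|P_1(1-Q_h)P_2^g\|\leq c\,h^\eta.$$
Together with \eqref{lip}, this gives for $g,g'\in\mathcal V$
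$$\|P_1(\pi(g)-\pi(g'))P_2\|\leq c\big(h^\eta+d(g,g')/h\big).$$
When $d(g,g')$ is small we take $h=d(g,g')^{1/2}$, and otherwise we use the trivial bound $2$. The theorem follows with $\gamma=\eta/2$. \qed

The induction step in lemma \ref{brackets} rests on the next estimate.

\begin{lem}\label{commutator}
Let $0<\tau\leq\sigma\leq1$, and let $X,W\in\fr k$ satisfy $|X|\leq\sigma$ and $|W|\leq\tau$. Put $Z=[X,W]$. For $|\varepsilon|\leq1$ and $0<h\leq h_0$, the two operators
\begin{gather*}
\int_0^1\!\!\int_0^1\pi(e^{yX}e^{xW})\big(\pi(e^{\varepsilon Z})-1\big)Q_h\,dx\,dy,\\
\int_0^1\!\!\int_0^1\big(\pi(e^{\varepsilon Z})-1\big)\pi(e^{xW}e^{yX})Q_h\,dx\,dy
\end{gather*}
have norm at most $c(|\varepsilon|^\alpha+\sigma^2\tau/h)$, where $c$ depends only on $\E$ and $K$.
\end{lem}

{\bf Proof of lemma \ref{brackets} assuming lemma \ref{commutator}:} If $Y,Y'\in\fr k$ have norm $O(h^{3/4})$, then $d(e^Ye^{Y'},e^{Y+Y'})=O(h^{3/2})$. By \eqref{lip}, we may thus split or merge a bounded number of such exponentials inside $\Phi_h$, at a cost $O(h^{1/2})$. For $k=1$ we replace $e^{Y+tW}$ by $e^{tW}e^Y$ if $W\in\fr h_1$, and by $e^Ye^{tW}$ if $W\in\fr h_2$. The invariance of $\Phi_h$ then gives the result.

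Suppose that the lemma holds for $k$ and all $b$. Let $X\in\W_1$, $W\in\W_k$, $Z=[X,W]$ and $|t|\leq h^{1-\eta_{k+1}}$. Write $\eta=\eta_k$ and put
$$\sigma=h^{2\eta/3},\qquad\tau=h^{1-\eta},\qquad\varepsilon=\frac t{\sigma\tau}.$$
Since $\eta\leq1/4$ and $\eta_{k+1}\leq\eta/6$, we have
$$\tau\leq h^{3/4}\leq\sigma,\qquad|\varepsilon|\leq h^{\eta/6},\qquad\sigma^2\tau/h=h^{\eta/3}.$$
Let $t'\in\{0,t\}$ and $x,y\in[0,1]$. The induction hypothesis, applied at the point $Y+t'Z$ with $b+1$ in place of $b$, gives
$$\Phi_h(e^{Y+t'Z})=\Phi_h(e^{Y+t'Z+x\tau W})+O(h^\eta).$$
Splitting the exponential and using the invariance of $\Phi_h$, we get
$$\Phi_h(e^{Y+t'Z})=O(h^\eta)+\begin{cases}\Phi_h(e^{y\sigma X}e^{x\tau W}e^{t'Z}e^Y)&\text{if }X\in\fr h_1,\\ \Phi_h(e^Ye^{t'Z}e^{x\tau W}e^{y\sigma X})&\text{if }X\in\fr h_2.\end{cases}$$
Integrate in $x$ and $y$, and subtract the case $t'=0$ from the case $t'=t$. As $tZ=\varepsilon[\sigma X,\tau W]$ and $Q_h$ commutes with $\pi(e^Y)$, lemma \ref{commutator} applies to $\sigma X$ and $\tau W$. It yields
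$$\|\Phi_h(e^{Y+tZ})-\Phi_h(e^Y)\|\leq c\big(h^\eta+h^{\alpha\eta/6}+h^{\eta/3}\big)\leq c\,h^{\eta_{k+1}}.$$
\qed

{\bf Proof of lemma \ref{commutator}:} For $x,y\in[0,1]$ and $|\varepsilon|\leq1$ we have
\begin{align}
d\big(e^{yX}e^{xW}e^{\varepsilon Z},\ e^{xW}e^{(\varepsilon+xy)Z}e^{yX}\big)&\leq c\,\sigma^2\tau,\label{bch1}\\
d\big(e^{\varepsilon Z}e^{xW}e^{yX},\ e^{yX}e^{(\varepsilon-xy)Z}e^{xW}\big)&\leq c\,\sigma^2\tau.\label{bch2}
\end{align}
Indeed, suppose first that $\sigma$ is small. By the Campbell--Hausdorff formula, both elements in \eqref{bch1} have logarithm $yX+xW+(\varepsilon+\frac{xy}2)Z$, and both elements in \eqref{bch2} have logarithm $yX+xW+(\varepsilon-\frac{xy}2)Z$, up to brackets of length $\geq3$ in $X$ and $W$. Each non zero such bracket contains $W$, so their sum is $O(\sigma^2\tau)$. If $\sigma$ is bounded below, it suffices to note that all four elements lie within $O(\tau)$ of $e^{yX}$.

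Let $\xi$ be a unit vector, $U_t=\pi(e^{tZ})$ and $f(y)=\pi(e^{yX})Q_h\xi$. We use \eqref{lip} together with \eqref{bch1}, for $\varepsilon$ and for $0$. Up to an error of norm $\leq c\sigma^2\tau/h$, the first operator sends $\xi$ to
$$\int_0^1\!\!\int_0^1\pi(e^{xW})U_{xy}(U_\varepsilon-1)f(y)\,dy\,dx=\int_0^1\pi(e^{xW})\big(R(U_\varepsilon-1)f\big)(x)\,dx.$$
By proposition \ref{one-param}, this vector has norm $\leq c|\varepsilon|^\alpha$. For the second operator we use \eqref{bch2} in the same way, with $U_t=\pi(e^{-tZ})$, with $-\varepsilon$ in place of $\varepsilon$, and with $f(x)=\pi(e^{xW})Q_h\xi$. \qed

\section{Proof of proposition \ref{one-param}}

The proposition is a real analogue of Lafforgue's fast Fourier transform inequality, lemma 4.4 of \cite{laf-jta}. The adaptation of that inequality to $\R$, by narrow frequency windows and Schur multipliers, is due to Yao. Lemma \ref{window} below is essentially the model estimate in section 3 of \cite{yao}. We give a short complete proof in the form that we need.

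For an integer $N\geq1$, let $[N]=\{0,\dots,N-1\}$ with the uniform probability measure. On $L^2([N];E)$ define
$$\mathcal F_Nf(a)=\esp{b\in[N]}e^{2\pi iab/N}f(b).$$
Bourgain's Hausdorff--Young inequality \cite{bourgain} implies that $\sup_{E\in\E}\|\mathcal F_N\|\to0$ as $N\to\infty$ (corollary 2.2 of \cite{laf-jta}). Fix $M\geq3$ such that
$$\sup_{E\in\E}\|\mathcal F_M\|\leq e^{-10},$$
and put $\alpha=1/\log M$.

\begin{lem}\label{window}
Let $\omega\in\R$ with $|\omega|\geq2\pi$. In the setting of proposition \ref{one-param}, suppose that $U_t=e^{tD}$, where $D$ is bounded and $\|D-i\omega\|\leq\frac{|\omega|}{2\pi M}$. Then $\|R\|\leq c|\omega|^{-\alpha}$, where $c$ depends only on $M$.
\end{lem}

{\bf Proof of proposition \ref{one-param} assuming lemma \ref{window}:} For a Schwartz function $\psi$, put $U(\psi)=\int\psi(t)U_t\,dt$ and $\hat\psi(\omega)=\int\psi(t)e^{i\omega t}dt$. For an interval $I=[\omega-\delta,\omega+\delta]$, let $E_I$ be the closed span of the ranges of the operators $U(\psi)$ with $\hat\psi$ supported in $I$. It is invariant under $(U_t)$. If $\xi$ is in the span of these ranges, the function $t\mapsto e^{-i\omega t}U_t\xi$ is bounded by $\|\xi\|$ and has Fourier transform supported in $[-\delta,\delta]$. By Bernstein's inequality, applied after composing with linear forms, its derivative is bounded by $\delta\|\xi\|$. So the generator $D$ of $(U_t)$ is bounded on $E_I$, and $\|D-i\omega\|\leq\delta$ there.

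Define $r>1$ by $r^2=1+\frac1{2\pi M}$, and let $\omega_k=2\pi r^k$. Choose a Schwartz function $\varphi$ such that $\hat\varphi$ equals $1$ on $[-\omega_0,\omega_0]$ and vanishes outside $[-\omega_1,\omega_1]$. Let $\varphi_k(t)=r^k\varphi(r^kt)$. Then $\varphi_{k+1}-\varphi_k=\psi_k^++\psi_k^-$, where $\widehat{\psi_k^\pm}$ is supported in $\pm[\omega_k,\omega_{k+2}]$, and $\|\psi_k^\pm\|_{L^1}$ does not depend on $k$. This support lies in the interval $I$ of center $\pm\omega_k$ and radius $\omega_k/(2\pi M)$. On $E_I$, lemma \ref{window} applies, and $\|U_\varepsilon-1\|\leq2\min(1,|\varepsilon|\omega_k)$. Also $\|(U_\varepsilon-1)U(\varphi)\|\leq|\varepsilon|\|\varphi'\|_{L^1}$. Since $U(\varphi_k)\to1$ strongly and $0<\alpha<1$, we conclude that
$$\|R(U_\varepsilon-1)\|\leq c|\varepsilon|+c\sum_{k\geq0}\omega_k^{-\alpha}\min(1,|\varepsilon|\omega_k)\leq c|\varepsilon|^\alpha.$$
\qed

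{\bf Proof of lemma \ref{window}:} By the norm of an operator valued kernel $k(x,y)$ on a probability space, we mean the norm of the corresponding integral operator on $E$-valued $L^2$ functions. If $A$ is a bounded operator and $u,v$ are scalar functions bounded by $1$, expanding the exponential gives
\begin{equation}\label{schur}
\|e^{u(x)v(y)A}k(x,y)\|\leq e^{\|A\|}\|k(x,y)\|.
\end{equation}

Put $V_t=U_{2\pi t/|\omega|}=e^{tD'}$. Then $\|D'\mp2\pi i\|\leq1/M$, where $\pm$ is the sign of $\omega$, and so $\|D'\|\leq8$. Let $F_N$ be the operator on $L^2([N];E)$ with kernel $V_{ab/N}$. For $a,b\in[M]$ we have
$$V_{ab/M}=\exp\Big(\frac aM\cdot\frac bM\cdot M(D'\mp2\pi i)\Big)e^{\pm2\pi iab/M}.$$
Hence $\|F_M\|\leq e\|\mathcal F_M\|\leq e^{-9}$ by \eqref{schur}.

Next write $a,b\in[MN]$ as $a=Nj+a'$ and $b=Mb'+k$, with $j,k\in[M]$ and $a',b'\in[N]$. Then
$$\frac{ab}{MN}=\frac{a'}N\cdot\frac kM+\frac{a'b'}N+jb'+\frac{jk}M.$$
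By \eqref{schur}, removing the first term costs a factor at most $e^8$. The remaining kernel $V_{a'b'/N}V_{jb'}V_{jk/M}$ is that of a composition of three operators. The first is $F_M$, from the variable $k$ to $j$. The second is the isometry of pointwise multiplication by $V_{jb'}$. The third is $F_N$, from $b'$ to $a'$. Thus
$$\|F_{MN}\|\leq e^8\|F_M\|\|F_N\|\leq e^{-1}\|F_N\|,$$
and $\|F_{M^n}\|\leq e^{-n}$ for all $n\geq0$.

Choose $N=M^n$ such that $\beta=\frac{|\omega|}{2\pi N}$ lies in $(1/M,1]$. Write $x,y\in[0,1)$ as $x=(a+u)/N$ and $y=(b+v)/N$, with $a,b\in[N]$ and $u,v\in[0,1)$. Then
$$Nxy=\frac{ab}N+xv+u\frac bN.$$
The kernel $V_{ab/N}$ on $[0,1)^2$ has norm $\|F_N\|$. By two applications of \eqref{schur}, the operator $R'$ with kernel $V_{Nxy}$ has norm at most $e^{16-n}$. Finally $Rf(x)=R'f(\beta x)$, so
$$\|R\|\leq M^{1/2}e^{16}N^{-\alpha}\leq M^{1/2}e^{16}(|\omega|/2\pi)^{-\alpha}.$$
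\qed

\section{Extension to Lie groups and $p$-adic algebraic groups}

In this section $H$ is a compactly generated group, which is either a real Lie group or the group of points of a linear algebraic group over a finite extension of $\Q_p$. For $a\in H$ put
$$\fr u(a)=\{Y\in\mathrm{Lie}\,H:\Ad(a)^kY\to0\text{ as }k\to+\infty\}.$$
This subspace corresponds to the eigenvalues of $\Ad(a)$ of absolute value $<1$, so the convergence is exponential. In the $p$-adic case it consists of nilpotent matrices. Hence $\exp$ is defined on it in both cases.

The next lemma is a version of the quantitative Mautner argument of \cite{laf-duke} and of section 5 of \cite{liao}. We count the trivial group as a higher rank group.

\begin{lem}\label{mautner}
Let $\Delta$ be a higher rank group or a lattice in one, let $\rho:\Delta\to H$ be a continuous homomorphism, and let $\Sigma\subset\Delta$ be finite. Suppose that the closed subgroup generated by $\rho(\Delta)$ and the sets $\exp\fr u(\rho(a))$, $a\in\Sigma$, contains a closed normal subgroup $L$ of $H$ with $H/L$ compact. Then $H$ has strong Banach property (T).
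\end{lem}

{\bf Proof:} Let $\E$ and $\ell$ be as in definition \ref{def-T}, and take $s_1,t,m_n$ from theorem \ref{criterion}. We omit $\rho$ from the notation. Choose $\kappa>0$ such that $\ell(g)\leq\kappa(|g|+1)$ and $\|\Ad(g)\|\leq e^{\kappa|g|}$ for $g\in\Delta$. Choose $\gamma>0$ such that $|\Ad(a)^kY|=O(e^{-\gamma k})$ for all $a\in\Sigma$ and $Y\in\fr u(a)$. Let $f\in C_c(H)$ be real, of integral $1$, and smooth (locally constant in the $p$-adic case).

Let $s\leq s_1/\kappa$ and $(E,\pi)\in\E_{H,C+s\ell}$. Then $\|\pi(m_n)-P\|\leq ce^{-tn}$ uniformly in $\pi$, and the range of $P$ is fixed by $\Delta$. Let $a\in\Sigma$ and $Y\in\fr u(a)$. For large $k$, put $Y_k=\Ad(a)^kY$ and $n=\lfloor\gamma k/(2\kappa)\rfloor$. If $g\in\Delta$ and $|g|\leq n$, then $Y'=\Ad(g^{-1})Y_k$ has norm $\leq ce^{-\gamma k/2}$. Since $f$ is smooth,
$$\|(\pi(e^{Y_k})-1)\pi(g)\pi(f)\|=\|\pi(g)(\pi(e^{Y'})-1)\pi(f)\|\leq c\,e^{s\kappa n-\gamma k/2}.$$
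We integrate against $m_n$, replace $\pi(m_n)$ by $P$, and use $\pi(a)P=P$. This gives
\begin{align*}
\|(\pi(e^Y)-1)P\pi(f)\|&=\|\pi(a^{-k})(\pi(e^{Y_k})-1)P\pi(f)\|\\
&\leq c\,e^{s\kappa|a|k}\big(e^{-(1-s)\gamma k/2}+e^{-t\gamma k/(2\kappa)}\big).
\end{align*}
The right hand side tends to $0$ as $k\to\infty$, provided that $s$ is at most some $s_0>0$ depending only on $\kappa,\gamma,t$ and $\Sigma$. The range of $P\pi(f)$ is then fixed by $L$.

Choose a nonnegative $f_0\in C_c(H)$ such that $f_0(g)dg$ projects to the Haar probability measure of $H/L$. The operator $\pi(f_0)$ maps $L$-invariant vectors to $H$-invariant ones. So lemma \ref{idem} applies to the limit of the Cauchy sequence $f_0*m_n*f$ in $\CC^\E_{C+s\ell}(H)$. \qed

Let $G$ be a connected Lie group. A Levi decomposition gives $\mathrm{Lie}\,G=\fr s\oplus\fr a$, where $\fr s$ is the sum of the non compact simple factors, and the ideal $\fr a$ is the sum of the radical and the compact simple factors. The connected subgroup $A$ with Lie algebra $\fr a$ is closed, normal and amenable. The following fact is classical, and we recall how it follows from \cite{rag}.

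\begin{lem}\label{lattice}
If $\Gamma$ is a lattice in $G$, then its image in $G/A$ is a lattice, and $\Gamma$ is cocompact in $\Gamma A$.
\end{lem}

{\bf Proof:} Let $A_0$ be the solvable radical of $G$. By Auslander's theorem (\cite{rag}, theorem 8.24), the closure of the image of a discrete subgroup in $G/A_0$ has solvable identity component. As $A/A_0$ is compact, the same is true of the closure of the image of $\Gamma$ in $G/A$. This closure has finite covolume. By Borel's density theorem its Lie algebra is an ideal, hence zero. So the image is a lattice, and $\Gamma\cap A$ is a lattice in $A$ (\cite{rag}, theorem 1.13).

Let $B$ be the identity component of the closure of $(\Gamma\cap A)A_0$. It is solvable, of finite index in that closure, and cocompact in $A$. Thus $\Gamma\cap B$ is a lattice in $B$, and it is cocompact by Mostow's theorem (\cite{rag}, theorem 3.1). Hence $\Gamma\cap A$ is cocompact in $A$. \qed

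{\bf Proof of theorem \ref{classif} (a):} Clearly (i) implies (ii). Assume (ii). Strong property (T) passes from a lattice to the ambient group \cite{dls}, so $G$ has it. It implies Kazhdan's property (T) and passes to quotients. It fails for simple Lie groups of real rank one (\cite{laf-duke}; see also the introduction of \cite{dlds}). This proves (iii).

Assume (iii). Every simple factor of $\fr s$ has real rank $\geq2$, so the simply connected group $S$ with Lie algebra $\fr s$ is a higher rank group. Let $\rho:S\to G$ be the natural homomorphism, and put
$$H=\Gamma A,\qquad\Delta=\rho^{-1}(H).$$
The map $S\to G/A$ is a covering. By lemma \ref{lattice}, $\Delta$ is either $S$ or a lattice in $S$, and $H=\rho(\Delta)A$ is closed of finite covolume in $G$. In particular $H$ has property (T), and so it is compactly generated. Cocompact lattices inherit strong Banach property (T) \cite{laf-jta}, so it suffices to show that lemma \ref{mautner} applies to $H$.

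Let $\fr v$ be the span of the subspaces $\fr u(\rho(a))$, $a\in\Delta$. Choose a finite set $\Sigma\subset\Delta$ whose elements already give this span. The space $\fr v$ is $\Delta$-invariant, hence $S$-invariant by Borel's density theorem. We claim that it contains every non trivial irreducible $S$-submodule $V$ of $\fr a$.

If not, then $V\cap\fr v=0$, so all eigenvalues of $\Delta$ on $V$ have modulus $1$. On an irreducible component of $V\otimes\C$, the group $\Delta$ acts irreducibly (by Borel density) and with bounded traces. Its image spans the full matrix algebra by Burnside's theorem, and is therefore bounded. So $\Delta$ preserves a positive definite hermitian form, and by Borel density so does $S$. This is impossible, because $S$ acts non trivially and has no compact factor. The claim follows, that is, $[\fr s,\fr a]\subset\fr v$.

Let $\fr n$ be the Lie algebra generated by $[\fr s,\fr a]$, and let $N$ be the corresponding connected subgroup. We have $\fr a=\fr z\oplus[\fr s,\fr a]$, where $\fr z$ is the centralizer of $\fr s$ in $\fr a$. Both $\fr s$ and $\fr z$ normalize $[\fr s,\fr a]$, so $\fr n$ is an ideal of $\mathrm{Lie}\,G$. Modulo $\overline N$, the groups $\rho(S)$ and $A$ commute. Hence $L=\overline{\rho(\Delta)N}$ is normal in $H$, and $H/L$ is a continuous image of $A$. This quotient is amenable and has property (T), so it is compact. Finally, the closed subgroup generated in lemma \ref{mautner} contains $L$, because its Lie algebra contains $\fr v$ and hence $\fr n$. \qed

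{\bf Proof of theorem \ref{classif} (b):} Only one implication needs a proof. Suppose that $G=\mathbf G(F)$ has property (T). Let $\mathbf S$ be the simply connected cover of the product of the $F$-isotropic almost $F$-simple factors of a Levi subgroup, and let $\rho:\mathbf S\to\mathbf G$ be the natural morphism. No factor has $F$-rank one, since otherwise $G$ would act with unbounded orbits on a Bruhat--Tits tree. So $\Delta=\mathbf S(F)$ is a higher rank group.

Let $\chi$ be a regular cocharacter of a maximal $F$-split torus of $\mathbf S$, and let $a$ be its value at a uniformizer. Let $\mathbf Z$ be the centralizer of $\rho\circ\chi$ in $\mathbf G$, and let $\mathbf U^\pm$ be the unipotent subgroups with $\mathbf U^\pm(F)=\exp\fr u(\rho(a)^{\pm1})$. Then $\mathbf Z$ normalizes $\mathbf U^\pm$, and the product map $\mathbf U^-\times\mathbf Z\times\mathbf U^+\to\mathbf G$ is an open immersion (\cite{cgp}, proposition 2.1.8). Since $G$ is Zariski dense in $\mathbf G$, the $F$-points of this open set generate $G$.

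It follows that the closed subgroup $L$ generated by $\mathbf U^+(F)$ and $\mathbf U^-(F)$ is normal, and that $G/L$ is a continuous image of $\mathbf Z(F)$. The quotient of $\mathbf Z$ by its solvable radical is anisotropic, so $\mathbf Z(F)$ is amenable. Thus $G/L$ is amenable and has property (T), so it is compact. Lemma \ref{mautner} applies with $\Sigma=\{a,a^{-1}\}$. \qed

\end{document}
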